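\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[A half line of eigenvalues]{A half line of eigenvalues for the
degenerate $p$-Laplace operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$p$-Laplace operator, nonlinear spectrum, Fredholm alternative,
relaxed Dirichlet problems}
\subjclass[2020]{35P30, 35J92, 47J10}

\begin{abstract}
For every $p>2$ and every $N\geq 2+p^2/(p-2)$, we construct a bounded domain
in $\R^N$ on which the Dirichlet eigenvalues of the $p$-Laplace operator fill
an interval. We also obtain a bounded open set on which every number
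$\lambda\geq(1+\varepsilon)\lambda_1$ is an eigenvalue. Thus the nonresonance
condition in the nonlinear Fredholm alternative may fail for all large
$\lambda$.
\end{abstract}
\maketitle

\section{Introduction}

Given a bounded open set $\Omega\subseteq\R^N$ and $1<p<\infty$, consider the
problem
\begin{equation}\label{eq:main}
\begin{cases}
-\Delta_p u=\lambda|u|^{p-2}u+f&\qquad\text{in $\Omega$}\,,\\
u=0&\qquad\text{on $\partial\Omega$}\,.
\end{cases}
\end{equation}
The \emph{spectrum} $\sigma(\Omega)$ is the set of $\lambda$'s for
which~\eqref{eq:main} with $f=0$ has a weak solution in
$W^{1,p}_0(\Omega)\setminus\{0\}$. According to the nonlinear Fredholm
alternative, if $\lambda\notin\sigma(\Omega)$ then~\eqref{eq:main} is solvable
for every $f\in W^{-1,p'}(\Omega)$ (see~\cite{fnss}). Colturato and
Degiovanni~\cite{cd} have extended this to bounded measures $f$ which vanish on
the sets of null $p$-capacity.

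The scope of such results depends on the size of $\sigma(\Omega)$. If $p=2$,
or if $\Omega$ is an interval, the spectrum is discrete. In general it is
closed, its minimum $\lambda_1(\Omega)$ is isolated, there is a second
eigenvalue, and minimax methods provide a divergent sequence of eigenvalues
(see~\cite{anane,at,gp,lindqvist}). It is a classical question whether
$\sigma(\Omega)$ must be countable, and even whether one can rule out that all
large numbers are eigenvalues (see the discussion in~\cite{lindqvist}).

Some anomalies are known. Binding and Rynne~\cite{br} found nonvariational
eigenvalues in the presence of a potential. Brasco and Franzina~\cite{bf}
found a nondiscrete spectrum when the two sides of the equation have different
homogeneities. For the pure problem, Bobkov~\cite{bobkov} has recently shown
that the Ljusternik--Schnirelman sequence need not exhaust the spectrum. These
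works do not produce an interval of eigenvalues of~\eqref{eq:main}. On a
finite graph, on the other hand, the spectrum is always
finite~\cite{colbrook}.

We show that in the degenerate range $p>2$ the spectrum can be almost as large
as the isolation of $\lambda_1$ permits.

\begin{thm}\label{thm:main}
Let $\varepsilon>0$ and assume that
\begin{equation}\label{eq:dim}
p>2\,,\qquad N\geq 2+\frac{p^2}{p-2}\,.
\end{equation}
Then:
\begin{itemize}
\item[$(a)$] there exist a bounded connected open set $\Omega\subseteq\R^N$
and $\lambda_*<\lambda^*$ such that
$\lambda_*\leq(1+\varepsilon)\lambda_1(\Omega)$ and
$[\lambda_*,\lambda^*]\subseteq\sigma(\Omega)$;
\item[$(b)$] there exists a bounded open set $\Omega\subseteq\R^N$ such that
\[
[(1+\varepsilon)\lambda_1(\Omega),+\infty[\ \subseteq\sigma(\Omega)\,.
\]
\end{itemize}
\end{thm}

For instance, one may take $p=4$ and $N=10$. In that case the Rayleigh
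quotient is real analytic and satisfies the Palais--Smale condition on the
unit sphere of $L^p$, and yet its critical values cover a half line. Our sets
are not smooth, the set in~$(b)$ is not connected, and we do not claim
that~\eqref{eq:dim} is sharp. The mechanism is specific to $p>2$.

Let us describe the idea. We attach to two fixed rooms infinitely many small
\emph{switches}, each with two stable states of slightly different energy. The
states can be chosen independently, and the sums of the energy gaps fill an
interval. This is the principle of Kupka's counterexample~\cite{kupka} to the
Morse--Sard theorem, and the argument on subsums goes back to
Kakeya~\cite{kakeya}.

The two states come from the degeneracy of the operator. If a solution is
constant on a shell, raising it by $\tau$ inside the shell costs $|\tau|^p$,
while the term $-\lambda|u|^p$ gains a multiple of $\tau^2$. For the forced
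problem~\eqref{eq:main}, this source of nonuniqueness was found by del Pino,
Elgueta and Man\'asevich~\cite{dem}. Here $f=0$, so the eigenfunction must
supply its own forcing. It does so through a thin tube which crosses the shell
and carries the opposite sign. A symmetry keeps this forcing balanced,
whatever the states of the other switches. Each switch works only for
$\lambda$ in a short interval, and~\eqref{eq:dim} leaves room for enough
switches to serve every $\lambda$.

Section~\ref{sect:aux} collects some auxiliary facts. The properties of the
switches are stated in Section~\ref{sect:switch}, and Theorem~\ref{thm:main}
is deduced from them in Section~\ref{sect:main}. The last two sections contain
the construction of the switches.

From now on~\eqref{eq:dim} is assumed, and $c,C$ denote positive constants
which may vary from line to line. For scalars or vectors we set
\[
a(\xi)=|\xi|^{p-2}\xi\,,\qquad
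\Phi(\xi,\eta)=|\xi+\eta|^p-|\xi|^p-p\,a(\xi)\cdot\eta\,.
\]
Since $p>2$, we have
\begin{gather}
\label{eq:Phi}
c\,(|\xi|^{p-2}|\eta|^2+|\eta|^p)\leq\Phi(\xi,\eta)
\leq C\,(|\xi|^{p-2}|\eta|^2+|\eta|^p)\,,\\
\label{eq:a}
\begin{gathered}
|a(\xi)-a(\eta)|\leq C(|\xi|+|\eta|)^{p-2}|\xi-\eta|\,,\\
(a(\xi)-a(\eta))\cdot(\xi-\eta)\geq c(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2\,.
\end{gathered}
\end{gather}
Functions are extended by $0$ across the boundaries on which they vanish. We
freely use the local boundedness of subsolutions and the Harnack
inequality~\cite{trudinger}, the $C^{1,\alpha}$ estimates up to a smooth
boundary~\cite{lieberman}, and Hopf's barrier argument~\cite{tolksdorf}.

\section{Potentials and subsolutions}\label{sect:aux}

If $G$ is a bounded open set, let $\cM(G)$ be the set of nonnegative Radon
measures on $G$ which belong to $W^{-1,p'}_{loc}(G)$. They vanish on sets of
null $p$-capacity, and Sobolev functions are integrated through their quasi
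continuous representatives. For $\nu\in\cM(G)$, the space $C^\infty_c(G)$ is
dense in $W^{1,p}_0(G)\cap L^p(\nu)$. Indeed, a bounded $v\geq0$ is the limit
of $\min\{\varphi_k^+,v\}$, where $\varphi_k\in C^\infty_c(G)$ and
$\varphi_k\to v$ in $W^{1,p}_0(G)$, and these functions can be mollified. By
monotonicity, the equation $\Delta_pv=a(v)\,\nu$ obeys the comparison
principle.

Potentials can be replaced by small holes. This is well
known~\cite{cm,dmm,dmmu}, and we include the version that we need.

\begin{lem}\label{lem:holes}
Let $\nu\in\cM(G)$. There exist compact sets $K_k\subseteq G$ and Lipschitz
functions $w_k:G\to[0,1]$, vanishing on $K_k$, such that:
\begin{itemize}
\item[$(a)$] $\{w_k\neq1\}$ lies within distance $1/k$ from the support of
$\nu$, its measure tends to $0$, and $|\nabla w_k|^p\to\nu$ weakly$^*$ in $G$;
\item[$(b)$] if $v_k\to v$ weakly in $W^{1,p}(G)$ and $v_k=0$ on $K_k$, then
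\[
\int_G|\nabla v|^p\,dx+\int_G|v|^p\,d\nu\leq\liminf_k\int_G|\nabla v_k|^p\,dx\,.
\]
\end{itemize}
If $G$ and $\nu$ are invariant under a change of sign of some coordinates, the
same can be required of $K_k$ and $w_k$.
\end{lem}

\begin{proof}
By restricting $\nu$ to larger and larger compact sets and mollifying, we get
nonnegative $V_k\in C_c(G)$ converging to $\nu$ weakly$^*$ and strongly in
$W^{-1,p'}_{loc}(G)$. Let $h>0$ be small. For each $x\in h\Z^N$ with
$V_k(x)>0$ put $B_x=B(x,h/(3k))$. Since $p<N$, there is a closed concentric
ball whose $p$-capacity in $B_x$ equals $V_k(x)h^N$. Let $K_k$ be the union of
these balls and $1-w_k$ the sum of their capacitary potentials. If $h=h(k)$ is
small enough, $(a)$ holds.

Let $v=0$ on $K_k$ and let $v_x$ be the mean of $v$ on $\partial B_x$. Taking
spherical means and using Jensen's inequality, we find
\[
\sum_x\int_{B_x}|\nabla v|^p\geq\sum_xV_k(x)h^N|v_x|^p
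\geq\int_GV_k|v|^p-\frac1k\,\|v\|^p_{W^{1,p}(G)}\,.
\]
The last step follows, for small $h(k)$, from the Poincar\'e inequality on the
cubes of side $h$ centered at the points $x$. Now let $(v_k)$ be as in~$(b)$.
Testing $V_k$ with $\zeta\min\{|v_k|,j\}^p$, where $\zeta$ is a cutoff
function, we get $\liminf_k\int V_k|v_k|^p\geq\int|v|^p\,d\nu$. Moreover, the
restriction of $\nabla v_k$ to the complement of $\bigcup B_x$ still converges
weakly to $\nabla v$. This gives~$(b)$.
\end{proof}

Potentials will be produced from subsolutions: if $H>0$ is locally Lipschitz
and $\Delta_pH\geq0$ in $G$, then $\Delta_pH/H^{p-1}\in\cM(G)$. For
nonnegative Lipschitz functions, each of the inequalities $\Delta_pH\geq0$ and
$\Delta_pH\geq H^{p-1}$ is preserved by taking maxima, and needs to be checked
only on $\{H>0\}$.

A \emph{chain} is a sequence of balls $B_0,\dots,B_n$ of radius at most $1$
such that $\frac14B_k\subseteq\frac12B_{k-1}$ for $k\geq1$.

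\begin{lem}\label{lem:chain}
There exist $q,\Theta>1$ with the following property. For $B=B(z,R)$ let
$\Gamma_B(x)=((1-|x-z|^2/R^2)^+)^q$. Then, for every chain, the function
\[
H=\max_{0\leq k\leq n}\Theta^{n-k}\,\Gamma_{B_k}
\]
satisfies $\Delta_pH\geq H^{p-1}$ outside $\frac14\overline{B_0}$.
\end{lem}

\begin{proof}
For $g>0$ we have
\begin{equation}\label{eq:power}
\Delta_p(g^q)=q^{p-1}(g^q)^{p-1}
\left[\frac{\Delta_pg}{g^{p-1}}+(q-1)(p-1)\frac{|\nabla g|^p}{g^p}\right].
\end{equation}
Hence, for large $q$, $\Delta_p\Gamma_B\geq\Gamma_B^{p-1}$ outside
$\frac14\overline B$. If $\Theta=2(4/3)^q$, then
$\Theta\,\Gamma_{B_{k-1}}\geq2>\Gamma_{B_k}$ on $\frac14\overline{B_k}$, so
the $k$-th function does not contribute to the maximum near that set.
\end{proof}

Let $O$ be a connected open set, $B_0\Subset O$ a ball of radius at most $1$
and $K\subseteq O$ a compact set. There is a chain in $O$ which starts from
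$B_0$ and covers $K$. Therefore:
\begin{equation}\label{eq:spread}
\begin{gathered}
\text{there is a Lipschitz $S\geq0$, with compact support in $O$,}\\
\text{such that $S>0$ on $K$ and $\Delta_pS\geq0$ outside
$\tfrac14\overline{B_0}$.}
\end{gathered}
\end{equation}

Finally, we consider the cylinder $\R\times B'$, where $B'$ is the unit ball
of $\R^{N-1}$. Its points are denoted by $(t,y)$, and $d=1-|y|$. Fix a smooth
radial function $\psi$, positive in $B'$, with
\[
\psi(1)=0\,,\qquad\psi'(1)<0\,,\qquad(p-1)\psi''(1)+(N-2)\psi'(1)=0\,.
\]
The second part of the next lemma says that a long tube forgets the profile of
its input. A similar argument is used for cones in~\cite{tolksdorf}.

\begin{lem}\label{lem:tube}
There exists $K\geq1$ such that the functions
\[
H_L=(e^{-Kt}-e^{-KL})\,\psi(y)\,,\qquad W_L=\Delta_pH_L/H_L^{p-1}
\]
have the following properties, with constants independent of $L$:
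\begin{itemize}
\item[$(a)$] $W_L\geq1$ for $t<L$; moreover, $W_L\leq Cd^{2-p}$ and
$|\nabla H_L|\geq ce^{-Kt}$ for $t<L-1$;
\item[$(b)$] for every $C_1\geq1$ there is $\vartheta<1$ such that, if
$\tau\leq L-3$ and $h$ solves $\Delta_ph=W_Lh^{p-1}$ in
$\{\tau<t<\tau+2\}$ with
\[
C_1^{-1}\leq m\leq h/H_L\leq M\leq C_1\,,
\]
then the oscillation of $h/H_L$ on $\{t=\tau+1\}$ is at most
$\vartheta(M-m)$.
\end{itemize}
\end{lem}

\begin{proof}
Write $H_L=g(t)\psi$. A computation gives
\begin{multline*}
\frac{\Delta_pH_L}{|\nabla H_L|^{p-2}}
=g''\psi+g\,[\Delta\psi+(p-2)\psi'']\\
+(p-2)\,\frac{g'^2g''\psi^3+2gg'^2\psi\psi'^2-gg'^2\psi^2\psi''}
{g'^2\psi^2+g^2\psi'^2}\,.
\end{multline*}
The square bracket vanishes on $\partial B'$, so it is $O(\psi)$. The first
two terms of the numerator are nonnegative, and the third contributes
$O((g+|g'|)\psi)$. Thus the right hand side is at least
$(g''-Cg-C|g'|)\psi$, which exceeds $H_L$ if $K$ is large. For $t<L-1$ it is
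at most $Ce^{-Kt}\psi$. Since $|\nabla H_L|\geq H_L$ and $\psi'(1)\neq0$,
assertion~$(a)$ follows.

In~$(b)$, multiply $h$ and $H_L$ by $e^{K\tau}$. Then $\Delta_ph$ is bounded,
so $h$ is bounded in $C^{1,\alpha}$ near $\{t=\tau+1\}$, up to the lateral
boundary. There, the nonnegative functions $MH_L-h$ and $h-mH_L$ solve linear
equations in divergence form. By~$(a)$, the leading coefficients are uniformly
elliptic and H\"older continuous, and the zero order coefficient is bounded.
One of the two functions is at least $\frac12(M-m)H_L$ at $(\tau+1,0)$. By the
Harnack inequality and the Hopf lemma for such equations (see
e.g.~\cite{an}), it is at least $c(M-m)H_L$ on the whole section.
\end{proof}

Consider the positive solutions of $-\Delta_pv=\lambda v^{p-1}$ in
$]1/2,3/2[\,\times B'$, with $0\leq\lambda\leq1$, which vanish on the lateral
boundary and satisfy $v(1,0)=1$. Let $\cF$ be the closure in
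$C^1(\overline{B'})$ of the set of their traces $v(1,\cdot)$.

\begin{lem}\label{lem:F}
The set $\cF$ is compact, and $f\geq cd$ for every $f\in\cF$.
\end{lem}

\begin{proof}
Harnack chains give $v\leq Cd^{-C}$ for $|t-1|<1/3$, so a small power of $v$
has bounded integral there. Since the zero extension of $v$ is a subsolution,
$v\leq C$ for $|t-1|<1/4$. We conclude by the $C^{1,\alpha}$ estimates and
Hopf's argument.
\end{proof}

\section{Switches}\label{sect:switch}

We write $x=(x_1,x^\perp)=(x_1,x_2,z)$ with $z\in\R^{N-2}$, and we set
\[
\gamma(x_1,x_2,z)=(-x_1,-x_2,z)\,.
\]
A function $v$ is called \emph{odd} if $v\circ\gamma=-v$. With a small number
$r>0$ we associate
\begin{equation}\label{eq:param}
\mu=r^p\,,\qquad s=\mu^{\frac1{p-2}}\,,\qquad\kappa=\mu^{\frac12}\,,\qquad
T=\log\frac1\mu\,,\qquad L=\frac{10}\kappa\,.
\end{equation}
Note that $\mu s^2=s^p$. The \emph{trunk} is the tube
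\[
\cT=\{-1<t<L\,,\ |y|<1\}\,,\qquad\text{where }
t=\frac{20-x_1}\kappa\,,\quad y=\frac{x^\perp}\kappa\,,
\]
and $\Sigma_t$ is its section at depth $t$.

\begin{defn}
Let $\Pi=\{|x_1|<11,\ |x_2|<9,\ |z|<4\}$. A \emph{switch} consists of a
continuous linear functional $\ell$ on $W^{1,p}(\Pi)$ and of an open set
$G=\gamma G\subseteq\Pi\cup\cT\cup\gamma\cT$ such that
\[
G\cap\{t<3\}=\cT\cap\{1<t<3\}\,.
\]
\end{defn}

For $f\in\cF$, let $\tilde f$ be the odd function on $G$ which equals
$(2-t)^+f(y)$ on the trunk and vanishes outside $\cT\cup\gamma\cT$. Given
$\lambda$, we denote by $m_+$, $m_0$, $m_-$ the minima of
\[
\int_G\bigl(|\nabla v|^p-\lambda\mu|v|^p\bigr)\,dx
\]
among the odd functions $v\in\tilde f+W^{1,p}_0(G)$ with $\ell(v)\geq0$,
$\ell(v)=0$, $\ell(v)\leq0$, respectively. They are attained when $\lambda\mu$
is small.

The following result is proved in Sections~\ref{sect:constr}
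and~\ref{sect:wells}.

\begin{thm}\label{thm:switch}
Let $\Lambda>2$. There exist $\beta,c,C,r_0>0$ such that, whenever
\[
0<r<r_0\,,\qquad 2\leq\lambda_0\leq\Lambda\,,\qquad
\beta\leq\kappa n\leq2^{p/2}\beta\,,
\]
one can find a switch with the following properties, for all $f\in\cF$ and
$\lambda\in[2,\Lambda]$:
\begin{itemize}
\item[$(a)$] every minimizer for $m_+$ or $m_-$ satisfies, in the trunk,
$v\geq0$ for $1<t<2$ and $|v|\leq Ce^{-ct}$ for $2\leq t\leq L/2$;
\item[$(b)$] if $0\leq\lambda_0-\lambda\leq s\kappa/T$, then
\[
m_0>m_+\,,\qquad c\,e^{-n}\leq r^N\kappa^p\,(m_+-m_-)\leq C\,e^{-n}\,.
\]
\end{itemize}
\end{thm}

We call $(r,\lambda_0,n)$ the \emph{type} of the switch. In case~$(b)$ we say
that the switch is \emph{active} at $\lambda$.

\section{Proof of Theorem~\ref{thm:main}}\label{sect:main}

Let $Q$ be a smooth, bounded and connected open subset of $\{x_1>x_3^2\}$
which coincides with this region near the origin. We take $Q$ so small that
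$\lambda_1(Q)>3$, and we put $\Lambda=2\lambda_1(Q)$. Let $r_i=2^{-i}$ and let
$s_i,\kappa_i,T_i$ be given by~\eqref{eq:param}. We only use $i\geq i_0$,
where $i_0$ is large. All constants in this section are independent of $i_0$.

Choose a subdivision of $[2,\Lambda]$ with mesh at most $s_i\kappa_i/T_i$ and
with $O(T_i/(s_i\kappa_i))$ points. For each of its points $\lambda_0$ and
each integer $n\in[\beta/\kappa_i,\beta/\kappa_{i+1}[$, take $i$ copies of a
switch of type $(r_i,\lambda_0,n)$. By~\eqref{eq:dim}, the number of switches
of generation $i$ is at most
\[
C\,\frac{i\,T_i}{s_i\kappa_i^2}\leq C\,i^2\,r_i^{-p-\frac p{p-2}}
=o\bigl(r_i^{-(N-3)}\bigr)\,.
\]
Hence we can scale them by the factor $r_i$ and center them at points of
\[
\{x_1=x_2=0\,,\ x_3=\sqrt{20r_i}\}
\]
which are close to the origin and at mutual distance at least $10r_i$. The
switches of all generations, with their trunks, then have disjoint closures.
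Each trunk lies in $Q$ for $t<-1/2$ and outside $\overline Q$ for $t>1/2$.

Let $G_j,\cT_j,\ell_j$ be the objects so placed. From now on $r_j,\kappa_j,n_j$
denote the parameters of the $j$-th switch, and $\varrho_j=r_j\kappa_j$ is the
radius of its trunk. We set
\[
Q_\tau=Q\cup\bigcup_j\bigl(\cT_j\cap\{t<\tau\}\bigr)\,,\qquad
\Omega=Q_2\cup\gamma Q_2\cup\bigcup_jG_j\,.
\]
As $i_0\to\infty$, the measure of $\Omega\setminus(Q\cup\gamma Q)$ tends to
$0$. Since $\partial Q\cap\partial(\gamma Q)$ has null surface measure, a
function of $W^{1,p}(\R^N)$ which vanishes a.e.\ outside $Q\cup\gamma Q$
belongs to $W^{1,p}_0(Q\cup\gamma Q)$. By compactness,
$\lambda_1(\Omega)\to\lambda_1(Q)$. So we may assume that
\begin{equation}\label{eq:l1}
\lambda_1(\Omega)>2\,,\qquad\lambda_1(Q)\leq(1+\varepsilon)\lambda_1(\Omega)\,.
\end{equation}

Let
\begin{gather*}
X=\Bigl\{v\in W^{1,p}_0(\Omega):\ \text{$v$ is odd},\ \text{$v\geq0$ in $Q_2$},\
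\int_Qv^p\,dx=1\Bigr\}\,,\\
J_\lambda(v)=\int_\Omega\bigl(|\nabla v|^p-\lambda|v|^p\bigr)\,dx\,.
\end{gather*}
The set $X$ is weakly closed. By the Sobolev inequality we may also assume
that
\begin{equation}\label{eq:coerc}
J_\lambda(v)\geq\tfrac12\|\nabla v\|_p^p-2\lambda
\qquad\text{for $v\in X$ and $\lambda\in[2,\Lambda]$}\,.
\end{equation}
Fix $\lambda\in[2,\Lambda]$ and let $I$ be the set of the switches which are
active at $\lambda$. For $\omega\in\{-1,1\}^I$ define
\[
M(\omega)=\min\{J_\lambda(v):\ v\in X\,,\
\omega_j\ell_j(v)\geq0\ \text{for all $j\in I$}\}\,,
\]
and let $M_0(\lambda)=\min_XJ_\lambda$. The odd extension of the first
eigenfunction of $Q$ is always admissible. Hence these minima exist, and the
minimizers are uniformly bounded in $W^{1,p}_0(\Omega)$.

\begin{lem}\label{lem:euler}
Let $v$ be a minimizer for $M=M(\omega)$ or for $M=M_0(\lambda)$, and let
$\alpha_j$ be its value at the center of the section $\Sigma_1$ of $\cT_j$.
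Then:
\begin{itemize}
\item[$(a)$] after scaling, $v/\alpha_j$ has trace $f_j\in\cF$ on that
section, and it is a minimizer in the $j$-th switch with datum $f_j$, under
the constraint on $\ell_j$ if there is one;
\item[$(b)$] $-\Delta_pv=\bigl(\lambda+\frac M2\chi_{Q\cup\gamma Q}\bigr)a(v)$
in $\Omega$;
\item[$(c)$] $c\varrho_j\leq\alpha_j\leq C\varrho_j$ for every $j$.
\end{itemize}
\end{lem}

\begin{proof}
For $\varphi\in C^\infty_c(Q_2)$, we may replace $v$ by $|v+\tau\varphi|$ in
$Q_2$, extend oddly and normalize. This gives the equation of~$(b)$ in $Q_2$.
Its coefficient is bounded, and it is nonnegative by~\eqref{eq:coerc}. Thus
$v>0$ in $Q_2$ and $f_j\in\cF$.

By $(a)$ of Theorem~\ref{thm:switch}, replacing $v$ in $G_j$ by a minimizer
with the same datum and constraint does not lead out of $X$. This
proves~$(a)$. In an active switch we have $m_0>m_+>m_-$, so that
$\ell_j(v)\neq0$. Consequently $v$ solves the equation in every $G_j$ against
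odd test functions, hence, by symmetry, against all test functions. A
partition of unity gives~$(b)$.

By the normalization, the bound in $W^{1,p}_0(\Omega)$, the Harnack inequality
and Hopf's argument, we have $v\geq c\operatorname{dist}(\cdot,\partial Q)$ in
$Q$. A Harnack chain of bounded length yields $\alpha_j\geq c\varrho_j$.

For the upper bound, note that $(b)$ implies $|v|\leq C$ and
$-\Delta_p|v|\leq A_0^{p-1}$ for some constant $A_0$. Given a large $\tau$,
push $\partial Q$ outward at the mouth of each trunk by a smooth bump of
height $3\tau\varrho_j$ and width $r_j$. Since
$\varrho_j=r_j^{1+p/2}=o(r_j^2)$, the resulting domain
$\widetilde Q\supseteq Q_\tau$ is $C^2$-close to $Q$ if $i_0$ is large in terms
of $\tau$. Hence the solution $\Psi\in W^{1,p}_0(\widetilde Q)$ of
$-\Delta_p\Psi=1$ is comparable to the distance from $\partial\widetilde Q$.
On the sections $\Sigma_1$ and $\Sigma_\tau$ of $\cT_j$, it is therefore
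comparable to $\tau\varrho_j$, with constants independent of $\tau$.

Given $\epsilon>0$, let $A$ be the least number $A\geq A_0$ such that
$|v|\leq A(\Psi+\epsilon)$ on the section $\Sigma_\tau$ of every trunk. By
comparison, the same inequality holds in $Q_\tau$, whence
$\alpha_j\leq A(C\tau\varrho_j+\epsilon)$. From $(a)$ of
Theorem~\ref{thm:switch} we get
\[
|v|\leq Ce^{-c\tau}A(\Psi+\epsilon)\qquad\text{on every section $\Sigma_\tau$}\,.
\]
We fix $\tau$ so that $Ce^{-c\tau}<1$. Then $A=A_0$, and $(c)$ follows as
$\epsilon\to0$.
\end{proof}

\begin{lem}\label{lem:cover}
Let $n_*=\min_jn_j$. If $i_0$ is large, then for every
$\lambda\in[2,\Lambda]$ the values $M(\omega)$ cover the interval
$[M_0(\lambda),M_0(\lambda)+ce^{-n_*}]$.
\end{lem}

\begin{proof}
Let $v$ be a minimizer for $M(\omega)$. In each switch with
$\omega_j'\neq\omega_j$, replace $v$ by a minimizer with the same datum and
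the opposite constraint. This changes $J_\lambda$ by
$\pm\alpha_j^pr_j^{N-p}(m_+-m_-)$, a quantity comparable to $e^{-n_j}$ by
Lemma~\ref{lem:euler} and Theorem~\ref{thm:switch}. Note that
$\sum_je^{-n_j}<\infty$. We make finitely many replacements and pass to a weak
limit, using~\eqref{eq:coerc}. The result is
\begin{equation}\label{eq:flip}
M(\omega')\leq M(\omega)+C\sum_{\omega_j'>\omega_j}e^{-n_j}
-c\sum_{\omega_j'<\omega_j}e^{-n_j}\,.
\end{equation}
In particular, $M$ is continuous for the product topology.

Enumerate $I$ so that $n_j$ is nondecreasing. By construction, each integer
$n\geq n_*$ occurs at least $i_0$ times. Hence
$\sum_{k>j}e^{-n_k}\geq i_0e^{-n_j-1}$. If $i_0$ is large, \eqref{eq:flip}
gives
\[
M(w,1,-1,-1,\dots)\leq M(w,-1,1,1,\dots)
\]
for every finite sequence $w$ of signs. In other words, the intervals
\[
I_w=[M(w,-1,-1,\dots),M(w,1,1,\dots)]
\]
satisfy $I_w\subseteq I_{(w,-1)}\cup I_{(w,1)}$. Given a point of
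$I_\emptyset$, we can choose the signs one after the other so that the point
stays in $I_w$. By continuity, it is a value of $M$.

Finally, $M(-1,-1,\dots)=M_0(\lambda)$, because of $(a)$ of
Lemma~\ref{lem:euler} and the inequality $m_-<m_+$. By~\eqref{eq:flip}, the
length of $I_\emptyset$ is at least $ce^{-n_*}$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:main}.}
The function $M_0$ is continuous and nonincreasing on $[2,\Lambda]$, with
$M_0(2)>0\geq M_0(\lambda_1(Q))$. Hence there exist
$\lambda_*\leq\lambda_1(Q)$ and $\lambda^*>\lambda_*$ such that
\[
-ce^{-n_*}\leq M_0(\lambda)\leq0\qquad
\text{for $\lambda\in[\lambda_*,\lambda^*]$}\,.
\]
For each such $\lambda$, Lemma~\ref{lem:cover} provides $\omega$ with
$M(\omega)=0$. By $(b)$ of Lemma~\ref{lem:euler}, a corresponding minimizer is
an eigenfunction with eigenvalue $\lambda$. Its restriction to the component
of $\Omega$ containing $Q$ is an eigenfunction on that component. In view
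of~\eqref{eq:l1}, this proves~$(a)$.

Let now $\Omega$ be as in~$(a)$ and let $\theta=(\lambda_*/\lambda^*)^{1/p}$.
The sets $\theta^k\Omega$, $k\geq0$, have summable diameters, so they have
disjoint translates whose union is bounded. The first eigenvalue of this union
is $\lambda_1(\Omega)$, and its spectrum contains
\[
\bigcup_{k\geq0}\theta^{-kp}[\lambda_*,\lambda^*]=[\lambda_*,+\infty[\,.
\]
This proves~$(b)$.\qed

\section{The construction of a switch}\label{sect:constr}

We first prescribe a function, and then read off the potential for which it is
a solution. From now on, $o(\cdot)$ refers to $r\to0$ and is uniform in all
the other data. Define $\rho$ and $E$ by
\begin{equation}\label{eq:rhoE}
T^{p-1}\rho^{N-p}=\mu\,,\qquad r^N\kappa^ps^pE^{-p}=e^{-n}\,.
\end{equation}
Then $\log E=(1+o(1))\,n/p$. Since $N-1-p>2p/(p-2)$ by~\eqref{eq:dim}, we have
\begin{equation}\label{eq:thin}
\rho=o(1)\,,\qquad\kappa=o(\rho)\,,\qquad T^p\kappa^{N-1-p}=o(s^p)\,.
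\end{equation}

\smallskip\noindent\emph{The cavity.}
Let $\bar x=5e_2$, $R=|x-\bar x|$ and $A=\{1/4<R<1/2\}$. Let $Z=Z(R)$ be the
nonincreasing $C^1$ function which vanishes for $R\geq1/2$ and satisfies
\[
R^{N-1}|Z'(R)|^{p-1}=\int_{\max\{R,1/4\}}^{1/2}\tau^{N-1}\,d\tau
\qquad\text{for $0<R<1/2$}\,.
\]
The function $V_0=1-\mu^{1/(p-1)}Z$ solves $\Delta_pV_0=-\mu\chi_A$ for $R>0$.
It equals $1$ for $R\geq1/2$, while $-V_0$ is comparable to $T$ for
$\rho\leq R\leq8\rho$.

By~\eqref{eq:spread} we fix two functions:
\begin{itemize}
\item $S_+$, with $O=\{3/2<R<13/4\}$ and $B_0=B(\bar x+3e_1,1/8)$, such that
$S_+>2$ on $\{R=2\}$;
\item $S$, with $O=B(0,4)\setminus\{|x|\leq1,\ x_1\leq-1/4\}$ and
$B_0=B(0,1/8)$, so large on $\{|x|=2\}$ that $S_-=T\,S((x-\bar x)/\rho)$
exceeds $-V_0$ on $\{R=2\rho\}$.
\end{itemize}
Neither $S_+$ nor $S$ depends on $r$. We set
\[
V=\begin{cases}
S_+&\text{if $R\geq2$}\,,\\
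\max\{S_+,R\}&\text{if $1\leq R\leq2$}\,,\\
V_0&\text{if $4\rho\leq R\leq1$}\,,\\
-\max\{S_-,-V_0\}&\text{if $2\rho\leq R\leq4\rho$}\,,\\
-S_-&\text{if $R\leq2\rho$}\,.
\end{cases}
\]
This function is Lipschitz, with $|V|\leq CT$ and $|\nabla V|\leq CT/\rho$. We
have $\Delta_p|V|\geq0$ except on $\overline A$ and on the two small balls
where $S_\pm$ fail to be subsolutions. We call these two balls the
\emph{roots}.

To let a tube reach the inner root, we remove the sleeve
\[
Y=\{x_1\leq-\rho/2\,,\ |(x-\bar x)^\perp|\leq2\kappa\}
\]
and define the cavity as
\[
\cC=\bigl(\{V\neq0\}\cup\{4\rho<R<1\}\bigr)\setminus Y\,.
\]

\smallskip\noindent\emph{The feed.}
The trunk will feed the outer root of $\cC$ and the inner root of $\gamma\cC$.
Put
\[
q_+=\bar x+3e_1\,,\quad l_+=1\,,\quad T_+=1\,,\qquad\quad
q_-=-\bar x\,,\quad l_-=\rho\,,\quad T_-=T\,.
\]
Consider the two polygonal lines with vertices $(10+\kappa)e_1$, $8e_1$,
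$8e_1\pm\bar x$, $q_\pm$. Along each of them we take a chain from the first
vertex to $q_\pm$. The ball centered at distance $\tau$ from $q_\pm$ along the
line has radius $\max\{\kappa,(l_\pm-\tau)/8\}$, and the steps are between
$1/20$ and $1/8$ of the current radius. Each chain has $O(1/\kappa)$ balls,
and only a bounded number of them, the last ones, meet $B(q_\pm,3l_\pm/4)$.

Let $H_\pm$ be the functions of Lemma~\ref{lem:chain}, multiplied by $CT_\pm$
so that $H_+>S_+$ on the outer root and $H_-\circ\gamma>S_-$ on the inner
root. Let
\[
H=\max\{E\,H_L(t,y),\,H_+,\,H_-\}\,,\qquad P=\{H>0\}\cap\{t>4\}\,,
\]
where $H_L$ is extended by $0$ outside the trunk. We have
$H_\pm\leq e^{C/\kappa}$, while $H_L\geq e^{-C/\kappa}$ on the quarter of the
first ball of the chains. We fix $\beta$ so large that $EH_L>H_\pm$ there. By
Lemmas~\ref{lem:chain} and~\ref{lem:tube},
\[
W_H:=\Delta_pH/H^{p-1}\in\cM(P)\,,\qquad W_H\geq1\,.
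\]
Moreover,
\begin{equation}\label{eq:sizeH}
H\leq CT_\pm\quad\text{in $B(q_\pm,3l_\pm/4)$}\,,\qquad
T_\pm^p\,l_\pm^{N-p}\leq1\,.
\end{equation}
By construction, $P\cap\gamma P=\cC\cap\gamma\cC=\emptyset$ and
\begin{equation}\label{eq:overlap}
P\cap\cC\subseteq B(q_+,l_+/3)\,,\qquad
P\cap\gamma\cC\subseteq B(q_-,l_-/3)\,.
\end{equation}
For the second inclusion, note that the thin part of the inner chain runs in
$\gamma Y$, and that $V\circ\gamma=0$ in
$B(q_-,\rho)\cap\{x_1\geq\rho/4\}$.

\smallskip\noindent\emph{The potential.}
Let $D=P\cup\gamma P\cup\cC\cup\gamma\cC$. Let $\widehat U$ be the odd
function on $D$ which equals $\max\{H,V\}$ on $P\cap\cC$ and
$\max\{H,-V\circ\gamma\}$ on $P\cap\gamma\cC$, and equals $H$ or $V$ at the
points which belong only to $P$ or only to $\cC$. It is locally Lipschitz.
Since $H$ prevails on the roots, we can write
\begin{equation}\label{eq:W}
\Delta_p\widehat U=a(\widehat U)\,W\qquad\text{in $D$}\,,
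\end{equation}
where the $\gamma$-invariant measure $W$ satisfies:
\begin{itemize}
\item $W\geq0$ outside $A\cup\gamma A$, and $W=W_H$ on
$P\setminus\overline{\cC\cup\gamma\cC}$;
\item $W=-\mu V_0^{1-p}\chi_A$ on $\cC\cap\{4\rho<R<1\}$;
\item $W$ is the surface measure on $\cC\cap\{R=1\}$.
\end{itemize}

The function $\widehat U$ does not vanish on the sleeve. Let
$\zeta_Y=\min\{1,\operatorname{dist}(\cdot,Y)/\kappa\}$ and
$Y'=\cC\cap\{\zeta_Y<1\}$. Let $U$ be the odd function equal to $\zeta_YV$ on
$Y'$ and to $\widehat U$ outside $Y'\cup\gamma Y'$. Then $U$ vanishes on
$\partial D\setminus(\Sigma_4\cup\gamma\Sigma_4)$. On $Y'$ the gradients of
$U$ and $\widehat U$ are bounded by $CT/\kappa$, and
\begin{equation}\label{eq:sleeve}
(T/\kappa)^p\,|Y'|+\int_{Y'}|\widehat U|^p\,d|W|
\leq CT^p\kappa^{N-1-p}=o(s^p)\,.
\end{equation}
Here $|\widehat U|^p|W|=|V|\,|\Delta_pV|$. Near $Y'$ the measure $\Delta_pV$
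is nonpositive for $R<1$ and nonnegative for $R>1/2$. Testing with cutoff
functions of width $\kappa$, we bound its variation on $Y'$ by
$C(T/\rho)^{p-1}\kappa^{N-2}$, which gives~\eqref{eq:sleeve}.

Let $c_0$ be the $p$-capacity of $\{R\leq1/2\}$ in $\{R<1\}$ and let
\begin{equation}\label{eq:g}
g(\tau)=c_0|\tau|^p-\frac{p(p-1)}2\,|A|\,\tau^2+p\,b\,|A|\,\tau\,.
\end{equation}
We fix $b>0$ so small that
\begin{equation}\label{eq:gwells}
g_-:=\min_{\tau\leq0}g(\tau)\ <\ g_+:=\min_{\tau\geq0}g(\tau)\ <\ g_0:=0\,.
\end{equation}
Let $G_0$ be obtained by adding to $D$ the piece $\cT\cap\{1<t\leq4\}$ and its
image under $\gamma$. We define
\[
\nu=W+\lambda_0\mu+b\,\mu s\,\chi_{A\cup\gamma A}\quad\text{on $D$}\,,\qquad
\nu=0\quad\text{on $G_0\setminus D$}\,.
\]
Since $\lambda_0\geq2$, we have $\nu\in\cM(G_0)$ for small $r$. Finally,
$\ell(v)$ is the mean of $v$ on the hemisphere $\{R=1/2,\ x_1>0\}$ minus its
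mean on $\{R=1,\ x_1>0\}$. Thus $\ell(U)=0$.

\section{The two states of a switch}\label{sect:wells}

In the next two lemmas we assume that
\[
0\leq\delta:=(\lambda_0-\lambda)\mu\leq s^{p-1}\kappa/T\,,
\]
which is the condition in $(b)$ of Theorem~\ref{thm:switch}. We also fix
$C_1\geq1$ and consider a $C^1$ function $F$ on $\overline{\Sigma_4}$ with
\begin{equation}\label{eq:F}
C_1^{-1}H\leq F\leq C_1H\,.
\end{equation}
We say that an odd function on $D$ \emph{has datum} $F$ if it equals $F$ on
$\Sigma_4$ and vanishes on $\partial D\setminus(\Sigma_4\cup\gamma\Sigma_4)$
in the Sobolev sense. For $\varphi\in W^{1,p}_0(D)$ we set
\[
\|\varphi\|^p=\int_D|\nabla\varphi|^p\,dx+\int_D|\varphi|^p\,dW^+\,.
\]

\begin{lem}\label{lem:approx}
There exist $\theta\in[C_1^{-1},C_1]$ and an odd function $u$ with datum
$F/\theta$ such that $u=U$ in $\cC$ and
\[
\Bigl|\int_Da(\nabla u)\cdot\nabla\varphi\,dx
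+\int_Da(u)\,\varphi\,d(W+\delta)\Bigr|\leq o(s^{p-1})\,\|\varphi\|
\]
whenever $\|\varphi\|<\infty$.
\end{lem}

\begin{proof}
Let $h_0$ and $h$ solve
\[
\Delta_ph_0=a(h_0)\,W_H\,,\qquad\Delta_ph=a(h)\,(W_H+\delta)
\qquad\text{in $P$}\,,
\]
with the value $F$ on $\Sigma_4$ and $0$ on the rest of $\partial P$. The
multiples of $H$ solve the first equation. By comparison, any bounds for
$h_0/H$ on a section $\Sigma_\tau$, with $4\leq\tau\leq L-3$, persist in all
of $P$ beyond that section. We apply $(b)$ of Lemma~\ref{lem:tube} on
consecutive segments of the trunk and obtain $\theta\in[C_1^{-1},C_1]$ with
\[
|h_0-\theta H|\leq e^{-c/\kappa}H\qquad\text{in $P\setminus\cT$}\,.
\]
Dividing $F$, $h_0$ and $h$ by $\theta$, we may suppose that $\theta=1$.

Choose $E'=CE$ with $h_0\leq E'$, and let $q^{p-1}=1+\delta$. Since
$W_H+\delta\leq q^{p-1}W_H$, the weak form of~\eqref{eq:power} shows that
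$E'(h_0/E')^q$ is a subsolution of the equation of $h$. Hence
\[
0\leq h_0-h\leq h_0-E'(h_0/E')^q\leq\delta\,h_0\log(E'/h_0)\,.
\]
Recall~\eqref{eq:sizeH} and that $\log E'\leq C/\kappa$. It follows that
\begin{equation}\label{eq:close}
|h-H|\leq C\epsilon\,T_\pm\quad\text{in $B(q_\pm,3l_\pm/4)$}\,,\qquad
\epsilon:=\frac\delta\kappa+e^{-c/\kappa}=o(s^{p-1})\,.
\end{equation}

By the Caccioppoli inequality and~\eqref{eq:sizeH}, the integrals of
$|\nabla h|^p+|\nabla H|^p$ and of $(h^p+H^p)\,W_H$ over $B(q_\pm,2l_\pm/3)$
are bounded. Test the difference of the equations of $h$ and $H$ with
$\zeta^2(h-H)$, where $\zeta$ is a cutoff function between
$B_\pm=B(q_\pm,l_\pm/2)$ and $B(q_\pm,2l_\pm/3)$. From~\eqref{eq:a},
\eqref{eq:sizeH} and~\eqref{eq:close} we get
\begin{multline}\label{eq:cacc}
\int_{P\cap B_\pm}(|\nabla h|+|\nabla H|)^{p-2}|\nabla(h-H)|^2\,dx\\
+\int_{P\cap B_\pm}(h+H)^{p-2}(h-H)^2\,dW_H\leq C\epsilon^2\,.
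\end{multline}

By~\eqref{eq:overlap}, there is a $\gamma$-invariant cutoff function $\eta$ on
$D$ which equals $1$ on $\cC$ and on $P\cap B(q_\pm,l_\pm/3)$, vanishes on
$P\setminus(B_+\cup B_-)$, and satisfies $|\nabla\eta|\leq C/l_\pm$ on
$P\cap B_\pm$. Let $u$ be the odd function with
\[
u=U+(1-\eta)(h-H)\quad\text{in $P$}\,,\qquad u=U\quad\text{in $\cC$}\,.
\]
On $P\cap\{0<\eta<1\}$ we have $\widehat U=H$, $W=W_H$ and
$\|(h-H)\nabla\eta\|_p\leq C\epsilon$. By~\eqref{eq:a}, \eqref{eq:cacc} and
H\"older's inequality, on this set $a(\nabla u)$ differs from both
$a(\nabla h)$ and $a(\nabla H)$ by $O(\epsilon)$ in $L^{p'}$. In the same way,
$a(u)$ differs from both $a(h)$ and $a(H)$ by $O(\epsilon)$ in $L^{p'}(W_H)$.

Now split $\varphi=(1-\eta)\varphi+\eta\varphi$. Since
$\|\nabla\eta\|_N\leq C$, both parts have norm at most $C\|\varphi\|$ by the
Sobolev inequality. For the first part we subtract the equation of $h$, and
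for the second one we subtract~\eqref{eq:W}. Three errors remain:
\begin{itemize}
\item the contribution of $\{0<\eta<1\}$, which is $O(\epsilon)\|\varphi\|$;
\item the contribution of $Y'\cup\gamma Y'$, which is $o(s^{p-1})\|\varphi\|$
by~\eqref{eq:sleeve};
\item the term $\delta\int a(u)\eta\varphi\,dx$, which is
$O(\delta T^{p-1})\|\varphi\|$.
\end{itemize}
Each of them is $o(s^{p-1})\|\varphi\|$.
\end{proof}

For $O=D$ or $O=G_0$ we set
\[
\widehat J_O(v)=\int_O\bigl(|\nabla v|^p-\lambda\mu|v|^p\bigr)\,dx
+\int_O|v|^p\,d\nu\,.
\]
The symbols $\omega=+,0,-$ refer to the constraints $\ell\geq0$, $\ell=0$,
$\ell\leq0$.

\begin{lem}\label{lem:wells}
Let $\theta$ and $u$ be as in Lemma~\ref{lem:approx}. The minimum of
$\widehat J_D$ among the odd functions with datum $F$ and constraint $\omega$
equals
\[
\theta^p\bigl[\widehat J_D(u)+2s^p\,(g_\omega+o(1))\bigr]\,.
\]
\end{lem}

\begin{proof}
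Write the competitors as $\theta(u+s\varphi)$, with $\varphi\in W^{1,p}_0(D)$
odd. Since $\ell(u)=0$, the constraint is imposed on $\ell(\varphi)$. By
Lemma~\ref{lem:approx},
\begin{multline}\label{eq:expand}
\mathcal I(\varphi):=\frac{\widehat J_D(u+s\varphi)-\widehat J_D(u)}{2s^p}
=\frac1{2s^p}\int_D\Phi(\nabla u,s\nabla\varphi)\,dx\\
+\frac1{2s^p}\int_D\Phi(u,s\varphi)\,d(W+\delta)
+b\int_{A\cap\cC}\frac{|u+s\varphi|^p-|u|^p}s\,dx+o(1)\|\varphi\|\,.
\end{multline}
Since $\mu s^2=s^p$, it follows from~\eqref{eq:Phi} that
\[
\mathcal I(\varphi)\geq c\|\varphi\|^p-C\|\varphi\|^2-C\|\varphi\|\,.
\]
As $\mathcal I(0)=0$ and $p>2$, the minimizers satisfy $\|\varphi\|\leq C$,
and each nonnegative contribution to~\eqref{eq:expand} is bounded.

\emph{Lower bound.} Along a sequence $r\to0$, let the minimizers converge to
$\varphi_*$ weakly in $W^{1,p}(\R^N)$. On compact subsets of $\{0<R<1/2\}$
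which do not meet the axis of the sleeve, we eventually have
\[
s^{-p}\,\Phi(\nabla u,s\nabla\varphi)\geq
c\,\mu^{-\frac1{p-1}}\,|\nabla Z|^{p-2}\,|\nabla\varphi|^2\,.
\]
Hence $\varphi_*$ equals a constant $\tau$ on $\{R<1/2\}$. On the sphere
$\{R=1\}$, away from the same axis, we have
$s^{-p}\Phi(u,s\varphi)\geq c\varphi^2/\mu$, and $W$ is the surface measure.
Hence $\varphi_*$ has null trace on this sphere. In particular
$\ell(\varphi)\to\tau$, so $\tau$ satisfies the constraint $\omega$.

On the shell $\{1/2<R<1\}$, outside $Y\cup Y'$, we have $\nabla u=0$. By lower
semicontinuity, the shell and its mirror image contribute at least
$c_0|\tau|^p$ in the limit. On $A\cap\cC$ the functions $u$ and
$-(W+\delta)/\mu$ are bounded and converge a.e.\ to $1$, while
$\varphi\to\tau$ in $L^p$. So the terms of order zero on $A$ converge to the
last two terms of~\eqref{eq:g}. All other contributions are nonnegative or
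$o(1)$. Therefore $\liminf\mathcal I(\varphi)\geq g(\tau)\geq g_\omega$.

\emph{Upper bound.} Let $\varphi_0$ be the capacitary potential which defines
$c_0$. Let $\zeta_\rho$ be a cutoff function equal to $0$ for $R\leq4\rho$ and
to $1$ for $R\geq8\rho$. Take $\varphi=\tau\,\zeta_Y\zeta_\rho\varphi_0$,
extended oddly, so that $\ell(\varphi)=\tau$ and $\|\varphi\|\leq C$. The
gradient term on $Y'$ is $o(1)$ by~\eqref{eq:sleeve}. By~\eqref{eq:Phi}
and~\eqref{eq:rhoE}, the gradient term on the rest of $\{4\rho<R<8\rho\}$ is
at most
\[
Cs^{2-p}\,T^{p-2}\rho^{N-p}+C\rho^{N-p}=\frac CT+o(1)=o(1)\,.
\]
The term with $\delta$ is $O(\delta T^{p-2}/\mu)=o(1)$. The remaining terms
converge to $g(\tau)$.
\end{proof}

Let $\widehat m_\omega$ be the minimum of $\widehat J_{G_0}$ among the odd
functions in $\tilde f+W^{1,p}_0(G_0)$ with constraint $\omega$. In the next
lemma, $\lambda\in[2,\Lambda]$ and $f\in\cF$ are arbitrary.

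\begin{lem}\label{lem:entrance}
If $r$ is small, then:
\begin{itemize}
\item[$(a)$] assertion $(a)$ of Theorem~\ref{thm:switch} holds for every
switch $(G_0\setminus K,\ell)$, where $K=\gamma K$ is a compact subset of
$G_0\cap\{t>3\}$, with constants independent of $K$;
\item[$(b)$] every minimizer $v$ for $\widehat m_\omega$ is of class $C^1$ on
$\overline{\Sigma_4}$, where $cd\leq v\leq Cd$.
\end{itemize}
\end{lem}

\begin{proof}
We use the coordinates $(t,y)$. In both cases, comparison with $\tilde f$
shows that $\int|\nabla v|^p\leq C$ on the trunk. The constraint does not
involve the trunk, so $v$ solves its equation there. Thus $w=|v|$ and $w=v^-$
satisfy
\[
-\Delta_pw\leq\Lambda\mu\kappa^p\,w^{p-1}\qquad\text{for $1<t<L-1$}
\]
and vanish on the lateral boundary. Let $e(\tau)$ be the integral of
$|\nabla w|^p$ over $\{\tau<t<L-\tau\}$. The Caccioppoli inequality and the
Poincar\'e inequality on the sections give
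$e(\tau+1)\leq C(e(\tau)-e(\tau+1))$. Hence $e(\tau)\leq Ce^{-c\tau}$, and
local boundedness yields $|v|\leq Ce^{-ct}$ for $2\leq t\leq L/2$. A barrier
also gives $|v|\leq Cd$ for $3/2\leq t\leq7$. Since $v^-$ vanishes on
$\Sigma_1$, the same argument on $\{1<t<L-\tau\}$ shows that $v^-\to0$ in
$W^{1,p}$ on $\{1<t<7\}$ as $r\to0$.

We continue along an arbitrary sequence $r\to0$. In case~$(a)$, a subsequence
converges in $C^1$ near $\overline{\Sigma_2}$ to a function which is
nonnegative and $p$-harmonic in $\{1<t<3\}$ and has its trace on $\Sigma_1$ in
$\cF$. By the Harnack inequality and Hopf's argument, the limit is at least
$cd$ on $\Sigma_2$. So $v\geq0$ on $\Sigma_2$ for small $r$. Testing the
equation with $v^-$ on $\{1<t<2\}$, we get $v\geq0$ there.

In case~$(b)$ the potential is bounded by $Cd^{2-p}$, so
$|\Delta_pv|\leq Cd$ and the convergence is $C^1$ near $\overline{\Sigma_4}$.
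The limit $v_*$ is nonnegative and nontrivial, and it satisfies
$0\leq\Delta_pv_*\leq Cd^{2-p}v_*^{p-1}$. Hopf's barrier $\phi$ is still a
subsolution in a thin boundary layer, because $\Delta_p\phi\geq c$ and
$d^{2-p}\phi^{p-1}\leq Cd$. Hence $v_*\geq cd$ on $\Sigma_4$, and $(b)$
follows.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:switch}.}
Let $0\leq\lambda_0-\lambda\leq s\kappa/T$ and let $v$ be a minimizer for
$\widehat m_\omega$. By Lemma~\ref{lem:entrance}, the trace $F$ of $Ev$ on
$\Sigma_4$ satisfies~\eqref{eq:F} with a fixed $C_1$. The restriction of $Ev$
to $D$ is a minimizer in Lemma~\ref{lem:wells}. If we replace it by a
minimizer with another constraint $\omega'$, we obtain
\[
\widehat m_{\omega'}\leq\widehat m_\omega
+2\theta^pE^{-p}s^p\,(g_{\omega'}-g_\omega+o(1))\,,
\qquad C_1^{-1}\leq\theta\leq C_1\,.
\]
We use this with $(\omega,\omega')$ equal to $(0,+)$, $(+,-)$ and $(-,+)$.
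By~\eqref{eq:gwells}, for small $r$,
\begin{equation}\label{eq:relaxed}
\widehat m_0-\widehat m_+\geq c\,s^pE^{-p}\,,\qquad
c\,s^pE^{-p}\leq\widehat m_+-\widehat m_-\leq C\,s^pE^{-p}\,.
\end{equation}

Now fix $r$, $\lambda_0$ and $n$. Let $K_k$ and $w_k$ be the
$\gamma$-invariant sets and functions given by Lemma~\ref{lem:holes} for $G_0$
and $\nu$. For large $k$ we have $w_k=1$ on $\{t\leq3\}$. Let $m_\omega^k$ be
the three minima for the switch $(G_0\setminus K_k,\ell)$. We claim that
\[
m_\omega^k(f_k,\lambda_k)\to\widehat m_\omega(f,\lambda)
\qquad\text{whenever $f_k\to f$ in $\cF$ and $\lambda_k\to\lambda$}\,.
\]
The lower bound follows from $(b)$ of Lemma~\ref{lem:holes} and the weak
continuity of $\ell$. For the upper bound, fix an odd
$\varphi_1\in C^\infty_c(G_0)$ with $\ell(\varphi_1)=1$. By density, it is
enough to consider competitors $\tilde f+\varphi$ with
$\varphi\in C^\infty_c(G_0)$. Since $w_k\varphi\to\varphi$ and
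$w_k\varphi_1\to\varphi_1$ weakly, there exist $\tau_k\to0$ such that $\ell$
takes the value $\ell(\varphi)$ at
\[
\tilde f_k+w_k(\varphi+\tau_k\varphi_1)\,.
\]
By $(a)$ of Lemma~\ref{lem:holes}, the energies of these functions converge to
$\widehat J_{G_0}(\tilde f+\varphi)$. The claim is proved.

As $\cF$ is compact, the convergence is uniform in $(f,\lambda)$. Hence, for
large $k$, the inequalities~\eqref{eq:relaxed} hold for $m^k_\omega$, with
$c/2$ and $2C$ in place of $c$ and $C$. By~\eqref{eq:rhoE}, this is
assertion~$(b)$ for $G=G_0\setminus K_k$. Assertion~$(a)$ is contained in
Lemma~\ref{lem:entrance}.\qed

\begin{thebibliography}{99}

\bibitem{anane} \textsc{A. Anane}, Simplicit\'e et isolation de la premi\`ere
valeur propre du $p$-laplacien avec poids, \textit{C. R. Acad. Sci. Paris
S\'er. I Math.} \textbf{305} (1987), 725--728.

\bibitem{at} \textsc{A. Anane and N. Tsouli}, On the second eigenvalue of the
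$p$-Laplacian, in: \textit{Nonlinear partial differential equations (F\`es,
1994)}, Pitman Res. Notes Math. Ser. \textbf{343}, Longman, 1996, 1--9.

\bibitem{an} \textsc{D. E. Apushkinskaya and A. I. Nazarov}, On the boundary
point principle for divergence-type equations, \textit{Rend. Lincei Mat.
Appl.} \textbf{30} (2019), 677--699.

\bibitem{br} \textsc{P. A. Binding and B. P. Rynne}, Variational and
non-variational eigenvalues of the $p$-Laplacian, \textit{J. Differential
Equations} \textbf{244} (2008), 24--39.

\bibitem{bobkov} \textsc{V. Bobkov}, Non-Ljusternik--Schnirelman eigenvalues
of the pure $p$-Laplacian exist, arXiv:2604.01138, 2026.

\bibitem{bf} \textsc{L. Brasco and G. Franzina}, A pathological example in
nonlinear spectral theory, \textit{Adv. Nonlinear Anal.} \textbf{8} (2019),
707--714.

\bibitem{cm} \textsc{D. Cioranescu and F. Murat}, Un terme \'etrange venu
d'ailleurs, in: \textit{Nonlinear partial differential equations and their
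applications, Coll\`ege de France Seminar, Vol. II}, Pitman, 1982, 98--138.

\bibitem{colbrook} \textsc{M. J. Colbrook}, Finiteness and exponential growth
of full graph $p$-spectra, arXiv:2609.20291, 2026.

\bibitem{cd} \textsc{M. Colturato and M. Degiovanni}, A Fredholm alternative
for quasilinear elliptic equations with right hand side measure, arXiv
preprint, 2015.

\bibitem{dmm} \textsc{G. Dal Maso and U. Mosco}, Wiener's criterion and
$\Gamma$-convergence, \textit{Appl. Math. Optim.} \textbf{15} (1987), 15--63.

\bibitem{dmmu} \textsc{G. Dal Maso and F. Murat}, Asymptotic behaviour and
correctors for Dirichlet problems in perforated domains with homogeneous
monotone operators, \textit{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}
\textbf{24} (1997), 239--290.

\bibitem{dem} \textsc{M. del Pino, M. Elgueta and R. Man\'asevich}, A
homotopic deformation along $p$ of a Leray--Schauder degree result and
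existence for $(|u'|^{p-2}u')'+f(t,u)=0$, $u(0)=u(T)=0$, $p>1$,
\textit{J. Differential Equations} \textbf{80} (1989), 1--13.

\bibitem{fnss} \textsc{S. Fu\v c\'\i k, J. Ne\v cas, J. Sou\v cek and
V. Sou\v cek}, \textit{Spectral analysis of nonlinear operators}, Lecture
Notes in Math. \textbf{346}, Springer, 1973.

\bibitem{gp} \textsc{J. P. Garc\'\i a Azorero and I. Peral Alonso}, Existence
and nonuniqueness for the $p$-Laplacian: nonlinear eigenvalues, \textit{Comm.
Partial Differential Equations} \textbf{12} (1987), 1389--1430.

\bibitem{kakeya} \textsc{S. Kakeya}, On the partial sums of an infinite
series, \textit{Sci. Rep. T\^ohoku Imp. Univ.} \textbf{3} (1914), 159--163.

\bibitem{kupka} \textsc{I. Kupka}, Counterexample to the Morse--Sard theorem
in the case of infinite-dimensional manifolds, \textit{Proc. Amer. Math. Soc.}
\textbf{16} (1965), 954--957.

\bibitem{lieberman} \textsc{G. M. Lieberman}, Boundary regularity for
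solutions of degenerate elliptic equations, \textit{Nonlinear Anal.}
\textbf{12} (1988), 1203--1219.

\bibitem{lindqvist} \textsc{P. Lindqvist}, A nonlinear eigenvalue problem, in:
\textit{Topics in mathematical analysis}, World Scientific, 2008, 175--203.

\bibitem{tolksdorf} \textsc{P. Tolksdorf}, On the Dirichlet problem for
quasilinear equations in domains with conical boundary points, \textit{Comm.
Partial Differential Equations} \textbf{8} (1983), 773--817.

\bibitem{trudinger} \textsc{N. S. Trudinger}, On Harnack type inequalities and
their application to quasilinear elliptic equations, \textit{Comm. Pure Appl.
Math.} \textbf{20} (1967), 721--747.

\end{thebibliography}

\medskip\noindent\emph{Convention for Sections~\ref{sect:constr}
and~\ref{sect:wells}.} In the definition of $\nu$, the function
$\chi_{A\cup\gamma A}$ is taken on the cavities only: it is the indicator of
$(A\cap\cC)\cup\gamma(A\cap\cC)$ and vanishes on the tubes inside the sleeves,
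as in~\eqref{eq:expand}.

\end{document}
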